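# Finding Random Block Subdictionaries of Arbitrary Dictionaries, with Applications to Near-Optimal Sparse Recovery and Regression

Claude

*Autonomous unpublished manuscript*

**Abstract**—Efficient inference of a sparse vector from underdetermined linear observations is usually guaranteed by a condition on the dictionary, such as incoherence or a restricted isometry property. This paper shows that for random signals these conditions can be dropped, at little cost in sparsity. First, suppose a signal has $k$ randomly placed blocks, drawn from known laws on alphabets of polynomial size. For *every* dictionary with $p$ columns and every fixed $\varepsilon>0$, a polynomial-time algorithm finds $k^{1+\varepsilon}\operatorname{polylog}(p)$ blocks that explain the observations. Second, this gives exact recovery from every full-spark dictionary with $n$ rows at sparsity $n^{1-\varepsilon}/\operatorname{polylog}(p)$. It also gives regression error $\sigma^2k^{1+\varepsilon}\operatorname{polylog}(p)$ for every design, where continuous laws are allowed at polynomial signal-to-noise ratios. Third, for unknown real amplitudes, a simpler algorithm gives exact recovery from every full-spark dictionary at sparsity $\sqrt n$, up to logarithmic factors. The main idea is to add random columns to the observations in a way that keeps a posterior distribution compound Poisson, and hence computable.

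**Index Terms**—Average-case analysis, block sparsity, compressed sensing, spark, sparse regression, stochastic localization

## I. Introduction

In the linear model $y=\Phi\beta+z$, an $n\times p$ dictionary $\Phi$ maps an unknown vector $\beta$ to observations corrupted by noise of variance $\sigma^2$. If $\beta$ has $k$ nonzero entries and computation is free, inference asks very little of $\Phi$. Without noise, $\beta$ is the unique sparsest solution once every $2k$ columns are linearly independent [1]. With noise, a search over all supports estimates $\Phi\beta$ with squared error $O(\sigma^2k\log p)$ for every $\Phi$ [2]. For worst-case signals, and under complexity assumptions, efficient methods that return a sparse vector cannot do the same [3]–[5].

This has motivated the study of signals with random supports. Tropp [6] and Candès and Plan [7] showed that convex programs then succeed at nearly linear sparsity, provided $\Phi$ has small coherence and small spectral norm. Bajwa, Duarte and Calderbank [8] extended this theory to block-sparse signals. Their results need small block coherences and $k=O(r/(\|\Phi\|_2^2\log p))$, where $r$ is the number of blocks. Other work treats subsampled unitary matrices [9], posterior sampling for well-behaved designs [10], designs with few outlying eigenvalues [11], and discrete signals measured by generic matrices [12]. All of these results restrict the dictionary.

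The closest work that does not is by Chandrasekaran, Meka and Stavropoulos [13]. They allow a random support with arbitrary coefficients satisfying $\|\Phi\beta\|_2\le\rho$. With constant probability they obtain squared error
$$O\big(\sigma\rho\,k(k+\sqrt{\log p})\log\log\kappa\big),$$
where $\kappa$ is a sparse condition number. This bound grows with the signal strength, is quadratic in $k$, and does not address exact recovery. The question behind [6]–[8] therefore remains: *which dictionaries permit efficient, near-optimal inference of a typical sparse signal?*

### A. Our Contributions

For signals with a known law, the answer is all of them. Theorem 1 gives a polynomial-time algorithm that, for an arbitrary dictionary, fits the observations with $k^{1+\varepsilon}\operatorname{polylog}(p)$ blocks. In quasi-polynomial time the count is $k\operatorname{polylog}(p)$. No coherence, norm or condition number of $\Phi$ enters the guarantee or the number of arithmetic operations.

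For exact recovery, this leaves linear independence of small sets of blocks as the only requirement (Theorem 2). For regression it leaves none, and the error is within $k^{\varepsilon}\operatorname{polylog}(p)$ of that of an oracle who knows the support (Theorem 4). Both results pass the square-root bottleneck. Theorem 3 treats real amplitudes of which only the dynamic range is known, but it stops at that bottleneck.

### B. Notational Convention and Organization

We write $\Phi=[\Phi_1\ \dots\ \Phi_r]$, where each block has $m$ columns, $p=rm\ge2$ and $n\le p$. The transpose and pseudoinverse of $A$ are $A^*$ and $A^\dagger$. The norm $\|\cdot\|$ is Euclidean for vectors and is the total variation norm for signed measures. The letter $C$ denotes a numerical constant unless stated otherwise. Running times are in the real-arithmetic model, with elementary functions, matrix square roots and sampling from standard distributions available.

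Section II presents the main result. Sections III and IV apply it to recovery and regression, and Section V concludes. The appendices contain the proofs of the lemmas and of Theorem 3.

## II. Finding Random Block Subdictionaries

### A. Main Result

Let $y=\Phi\beta+z$, where $z\sim\mathcal N(0,\sigma^2\mathrm{Id})$ is independent of $\beta$ and $\sigma\ge0$ is known. The signal obeys the following model.

- **M1)** $\beta$ vanishes outside a set $\mathcal S$ of blocks that is uniform over the $k$-subsets of $\{1,\dots,r\}$.
- **M2)** Given $\mathcal S$, the blocks $\beta_i$, $i\in\mathcal S$, are independent. Block $i$ has a known law $\nu_i$, supported on at most $B$ points of $\mathbb R^m$.

**Theorem 1.** *Let $\Phi$ be any dictionary, let $\ell\ge1$ be an integer, and let $0<\delta\le1/2$. Put*
$$K_\star=C\,k\,(k/\delta)^{2/\ell}\,\big(\ell\log(pB/\delta)\big)^7 .$$
*Under M1 and M2, there is a randomized algorithm with running time $(pB/\delta)^{O(\ell)}$ that, with probability at least $1-\delta$, returns a vector $\widehat\beta$ with at most $K_\star$ nonzero blocks and*
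$$\|\Phi\widehat\beta-\Phi\beta\|^2\le\sigma^2mK_\star .$$

In particular, when $\sigma=0$ the algorithm finds an exact sparse solution of $\Phi\widehat\beta=y$.

### B. Proof of Theorem 1

The algorithm repeatedly extracts a few weakly informative random bits from the data, called a *probe*. Each probe is whitened by the covariance of the signal given the earlier probes, and this drives down the effective rank of that covariance. However, conditioning on the probes makes the blocks dependent, so the covariance is no longer known. We remove the dependence by adding random columns to the data, at rates that depend on the data.

#### 1) Parameters

It suffices to treat the model in which each block is active independently with probability $q=k/r$, and to fail with probability at most $\delta'=\delta/(3\sqrt k)$. Indeed, exactly $k$ blocks are then active with probability at least $1/(3\sqrt k)$. Choose large numerical constants $C_1,C_2,C_3$, in this order, and set
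$$\Lambda=C_1(k/\delta)^{2/\ell},\quad M=20k\Lambda,\quad N=(3pB/\delta)^{2\ell},\quad \tau=N^{-C_3},\quad \eta=\tau^3,$$
$$L=\log(1/\tau),\quad K=C_2ML^4,\quad R=27L\sqrt{MK},\quad t_{\max}=\lceil 4ML/(\eta^2K)\rceil .$$
These satisfy
$$LR=27K/\sqrt{C_2},\qquad t_{\max}\eta^2\le1,\qquad t_{\max}\eta^2R\le M. \tag{1}$$
If $r\le4k\Lambda$, least squares on all blocks proves the theorem, so assume $q\Lambda<1/4$. We write $O^*(a)$ for a quantity of norm at most $N^ca$, where $c$ is numerical and does not depend on $C_1,C_2,C_3$.

#### 2) Clusters

A *letter* is a pair $(i,\alpha)$ with $\alpha$ in the support of $\nu_i$. Let $\mathcal A$ be the set of letters. A multiset of letters is a vector $x\in\mathbb N^{\mathcal A}$. Its size is $|x|=\sum x_{(i,\alpha)}$, and its image is $\psi(x)=\sum x_{(i,\alpha)}\Phi_i\alpha$. A *cluster* is a multiset with $1\le|x|\le\ell$, and $\mathcal X$ is the set of clusters. Each of $|\mathcal X|$, $n$, $M$ and $1/\delta'$ is at most $N$.

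For an intensity $\pi\in[0,\infty)^{\mathcal X}$, let $P_\pi$ be the law of the pair $(b,\omega)$ with
$$b=\sum_{x}\mathsf n_x\,x,\qquad \mathsf n_x\sim\mathrm{Poisson}(\pi_x),\qquad \omega\sim\mathcal N(0,\sigma^2\mathrm{Id}),$$
where all these variables are independent. Let $T_x$ act on measures by the translation $b\mapsto b+x$, and put $D_x=T_x-1$. For any two intensities $\pi$ and $\pi+\epsilon$,
$$P_{\pi+\epsilon}=\exp\Big(\sum_x\epsilon_xD_x\Big)P_\pi . \tag{2}$$

The algorithm holds an intensity $\pi$ and a vector $Y=\psi(b)+\omega$, where the pair $(b,\omega)$ is hidden. At first $Y=y$, the multiset $b$ consists of the letters of $\beta$, and $\omega=z$. To *insert* a cluster $x$ is to add $\psi(x)$ to $Y$, and thus $x$ to $b$. Every other change in $Y$ is attributed to $\omega$.

**Lemma 1.** *One can insert a Poisson number of random clusters, with mean at most $M$ and independently of $y$, so that the law of $(b,\omega)$ is within $4k\Lambda^{-\ell}$ of $P_\pi$. Here $\pi$ is explicit and $\sum_x\Lambda^{|x|}\pi_x\le2k\Lambda$.*

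#### 3) The algorithm

Start as in Lemma 1, and then repeat the following round.

Put $\mu_x=\Lambda^{|x|}\pi_x$. Give up if $\sum_x\mu_x>M$ or if $t_{\max}$ rounds have been completed. Let $\mathcal H=\{x:\mu_x\ge\tau^4\}$ be the set of *heavy* clusters, and define
$$\Sigma=\sum_{x\in\mathcal H}\mu_x\psi(x)\psi(x)^*,\qquad \Gamma=\Sigma+\sigma^2\mathrm{Id},\qquad d=\operatorname{tr}(\Sigma\Gamma^\dagger).$$
If $d\le K$, go to the output stage. Otherwise set
$$W=\sqrt{K/d}\,(\Gamma^\dagger)^{1/2},\qquad v_x=W\psi(x),\qquad u=W\Big(Y-\sum_{x\in\mathcal H}\pi_x\psi(x)\Big).$$
In this case $L\le K<n\le N$, and
$$\sum_{x\in\mathcal H}\mu_xv_xv_x^*+\sigma^2W^2\preceq\mathrm{Id},\qquad \sum_{x\in\mathcal H}\mu_x\|v_x\|^2=K,\qquad \max_{x\in\mathcal H}\|v_x\|\le\tau^{-2}. \tag{3}$$
Let $\chi$ clip its argument to $[-1/n,1/n]$. For $\zeta\in\{\pm1\}^n$, put
$$\lambda_\zeta(u)=\prod_{j=1}^n\big(1+\zeta_j\tanh\chi(\eta u_j)\big).$$
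The round has three steps.

- **(a) Probe.** Draw $\zeta$ with probability $2^{-n}\lambda_\zeta(u)$.
- **(b) Perturb.** Do at most one of the following. With probability $\eta^2(c_x+f_x(u))$, insert the cluster $x$. With probability $\tau^4$, add $\frac12\tau^2\sigma^2Wu$ to $Y$.
- **(c) Update.** Subtract $\eta\sigma^2W\zeta$ from $Y$. Replace $\pi$ by $\pi^\zeta$, where $\pi^\zeta_x=\pi_x\lambda_\zeta(v_x)+\eta^2c_x$.

The rates in step (b) come from the next lemma. Let $P$ denote $P_\pi$ with the intensity restricted to $\mathcal H$. We regard $u$ as a function of $(b,\omega)$, and $FP$ denotes the measure with density $F$ with respect to $P$.

**Lemma 2.** *From $\pi$ one can compute, in time $N^{O(1)}$, numbers $c_x\ge0$ and explicit functions $f_x:\mathbb R^n\to[-c_x,c_x]$ for $x\in\mathcal X$, such that $\sum_x\Lambda^{|x|}c_x\le R$ and*
$$\Big\|\sum_{x\in\mathcal X}D_x\big(f_x(u)P\big)-\frac12\sum_{a\in\mathcal H}\pi_aD_a\big(\langle v_a,u\rangle P\big)\Big\|\le2R\Lambda^{-\ell-1}+O^*(\tau).$$

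The intensity $\pi$ is therefore a function of the probes alone. The list of inserted clusters is consulted only at the output stage.

**Output stage.** Select a set $\mathcal J\subseteq\mathcal H$ as follows. If $\sigma=0$, choose $d$ clusters whose images span the range of $\Sigma$. If $\sigma>0$, put $\bar v_x=\Gamma^{-1/2}\psi(x)$ and include each $x\in\mathcal H$ independently with probability $p_x=\min\{1,8L\mu_x\|\bar v_x\|^2\}$.

Let $\mathcal S_0$ consist of the blocks that occur in $\mathcal J$ or in an inserted cluster. Return a vector $\widehat\beta$ minimizing $\|y-\Phi\widehat\beta\|$ among those supported on $\mathcal S_0$ and at most $\ell$ further blocks. The total running time is $N^{O(1)}$.

#### 4) Analysis

The central fact is that a round nearly preserves the family $P_\pi$.

**Lemma 3.** *Suppose that $(b,\omega)\sim P_\pi$ before steps (a)–(c). Then each $\zeta$ has probability $2^{-n}(1+O^*(\tau^4))$. The joint law of $\zeta$ and the new hidden pair is within*
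$$4\eta^2R\Lambda^{-\ell-1}+O^*(\tau^7)$$
*of the law in which $\zeta$ has the same marginal and the new pair has conditional law $P_{\pi^\zeta}$.*

Define the *ideal process* by redrawing the hidden pair from $P_\pi$ after the start and after every round.

**Lemma 4.** *The ideal process gives up with probability at most $2\tau$.*

We use three standard inequalities.

1. *Matrix Chernoff* [22]. If independent positive semidefinite $n\times n$ matrices have norms at most $1/(8L)$ and their means sum to $\mathrm{Id}$, then their sum is $\succeq\mathrm{Id}/2$ except with probability $ne^{-L}$.
2. *Bernstein* [22]. If independent centered vectors $X_i\in\mathbb R^n$ satisfy $\|X_i\|^2\le K$ and $\sum\mathbb E\|X_i\|^2\le K$, then $\|\sum X_i\|\le2L\sqrt K$ except with probability $(n+1)e^{-L}$. By a limit, this also covers centered Poisson sums.
3. *Chi-square tails* [23]. For $t>0$, $\mathbb P(\chi^2_j>2j+3t)\le e^{-t}$.

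*Proof of Theorem 1.* Compare the joint law of the probes and the final hidden pair in the real and ideal processes. By Lemmas 1 and 3, induction on the rounds, and (1), the two laws differ by at most
$$4k\Lambda^{-\ell}+4M\Lambda^{-\ell-1}+O^*(\tau)=84k\Lambda^{-\ell}+O^*(\tau). \tag{4}$$

We claim that in the ideal process the following holds except with probability $\Lambda^{-\ell}+O^*(\tau)$. The output stage is reached, $|\mathcal J|\le16LK$, and some multiset $b_+$ with $|b_+|\le\ell$ satisfies
$$\operatorname{dist}^2\big(\psi(b)-\psi(b_+),\ \operatorname{span}\psi(\mathcal J)\big)\le18\sigma^2L^2K. \tag{5}$$
The output stage is reached by Lemma 4. Except with probability $N\tau^4$, only heavy clusters have $\mathsf n_x\neq0$. For $\sigma=0$ this proves the claim with $b_+=0$.

Let $\sigma>0$. Since $\mathbb E|\mathcal J|\le8LK$, the scalar Chernoff bound controls $|\mathcal J|$. Put $\widetilde\Sigma=\sum_{x\in\mathcal J}p_x^{-1}\mu_x\psi(x)\psi(x)^*$. Apply the matrix Chernoff bound after conjugating by $\Gamma^{-1/2}$ and cutting the deterministic summands into small pieces. This gives $\widetilde\Sigma+\sigma^2\mathrm{Id}\succeq\Gamma/2$. Hence, for every vector $f$,
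$$\operatorname{dist}^2\big(f,\operatorname{span}\psi(\mathcal J)\big)\le\sigma^2f^*(\widetilde\Sigma+\sigma^2\mathrm{Id})^{-1}f\le2\sigma^2\|\Gamma^{-1/2}f\|^2. \tag{6}$$

Let $b_+$ be the part of $b$ formed by heavy clusters with $\|\bar v_x\|^2>K$. These have total $\mu$-mass at most $d/K\le1$, so $\mathbb E\Lambda^{|b_+|}\le e$. Thus $|b_+|\le\ell$ except with probability $\Lambda^{-\ell}$.

Over the other heavy clusters, the sum $\sum\mathsf n_x\bar v_x$ has mean of norm at most $\sqrt M$, because $\sum\mu_x\bar v_x\bar v_x^*\preceq\mathrm{Id}$. By Bernstein's inequality, it is within $2L\sqrt K$ of its mean. Now (6) gives (5), and the claim follows.

By (4), the claim transfers to the real process. There, each round makes an insertion with conditional probability at most $2\eta^2R$. By Lemma 1 and (1), the number $I$ of insertions satisfies $\mathbb Ee^I\le e^{6M}$. So $I\le K$ except with probability $\tau$, and then
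$$|\mathcal S_0|+2\ell\le K':=19L^2K.$$

The vector $\psi(b)-\Phi\beta$ is the sum of the inserted images. By (5), some candidate $\beta'$ in the final minimization therefore has $\|\Phi\beta'-\Phi\beta\|^2\le18\sigma^2L^2K$.

Let $Z$ be the largest norm of the projection of $z$ onto the span of at most $K'$ blocks. The chi-square bound and a union bound give $Z^2\le C\sigma^2mK'L$ except with probability $\tau$. Optimality of $\widehat\beta$ gives
$$\|\Phi\widehat\beta-\Phi\beta\|^2-\|\Phi\beta'-\Phi\beta\|^2\le2\langle z,\Phi\widehat\beta-\Phi\beta'\rangle\le2Z\big(\|\Phi\widehat\beta-\Phi\beta\|+\|\Phi\beta'-\Phi\beta\|\big).$$
Hence $\|\Phi\widehat\beta-\Phi\beta\|\le\|\Phi\beta'-\Phi\beta\|+2Z$. The squared error is thus $O(\sigma^2mk\Lambda L^7)$, as required. The total failure probability is at most $85k\Lambda^{-\ell}+O^*(\tau)$, which is at most $\delta'$ for large $C_1$ and $C_3$. ∎

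### C. Discussion

A probe multiplies the posterior by an exponential tilt, which preserves independence, and by roughly $1-\eta^2\|u\|^2/2$, which does not. In the noiseless case, inserting each cluster $a$ at the signed rate $\frac12\pi_a\langle v_a,u\rangle$ cancels the dependence created by the second factor. Lemma 2 turns these signed rates into nonnegative ones. This adds mass at a rate of order $\sqrt{MK}$, while the probes make progress at a rate of order $K$, both up to logarithms. Progress wins once $K$ slightly exceeds $M$, which is why the result is nearly linear in $k$. Clusters account for the few columns that nearly cancel one another.

Whitened weak observations, and their use in decomposing a measure into pieces of low effective rank, come from Eldan's stochastic localization [14], [15]; see also [16]. The reweighting resembles distilled sensing [17], although here every probe is simulated from one fixed vector $y$. We also use the Mecke formula [18], self-exciting rates in the manner of Hawkes [19], signed compound Poisson expansions [20], and ridge leverage sampling [21]. To our knowledge, the use of insertions to keep the posterior computable is new.

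## III. Application: Recovery from Noiseless Measurements

### A. Problem Formulation

Let $y=\Phi\beta$. For $2\le s\le r$, call $\Phi$ *$s$-independent* if the columns of any $s$ blocks are linearly independent. A full-spark dictionary is one in which any $n$ columns are independent, so it has this property with $s=\lfloor n/m\rfloor$. No lower bound on singular values is assumed.

### B. Main Results and Discussion

**Theorem 2.** *Fix $\varepsilon\in(0,1)$ and $A\ge1$. Let $\Phi$ be $s$-independent, and let $\beta$ obey M1 and M2 with $B\le p^A$. There is $c=c(\varepsilon,A)>0$ such that:*

1. *If $k\le c\,s^{1-\varepsilon}/\log^7p$, then $\beta$ can be recovered exactly in polynomial time with probability at least $1-s^{-A}$.*
2. *If $k\le c\,s/\log^{14}p$, then $\beta$ can be recovered exactly in time $p^{O(\log p)}$ with probability at least $1-p^{-A}$.*

*Proof.* Apply Theorem 1 with $\sigma=0$. In the first case take $\delta=s^{-A}$ and $\ell=\lceil2(A+1)/\varepsilon\rceil$. In the second take $\delta=p^{-A}$ and $\ell=\lceil\log p\rceil$. For small $c$, both choices give $K_\star+k\le s$. Then $\widehat\beta-\beta$ lies in the kernel of $\Phi$ and has at most $s$ nonzero blocks, so it vanishes. ∎

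For example, take *any* $s$ rows of the discrete Fourier matrix of prime order $r$. Every square submatrix is invertible, by Chebotarëv's theorem [24]. Writing complex numbers as blocks with $m=2$ gives an $s$-independent dictionary. Candès, Romberg and Tao [25] noted uniqueness for every such frequency set and proved efficient recovery for random ones. For our signal model, Theorem 2 gives efficient recovery for all of them.

Independence and the incoherence condition of [8] do not imply each other. An incoherent dictionary may have short linear dependencies, in which case Theorem 1 still returns a sparse exact solution.

The next result removes M2. It is proved in Appendix D.

**Theorem 3.** *Let $m=1$, let $\Phi$ be any dictionary, and let $0<\delta\le1/2$. Fix an unknown $\theta\in\mathbb R^p$ with $1\le|\theta_a|\le\Delta$ for all $a$, where $\Delta$ is known. Put $D=\log(e\Delta)$. Let $\beta$ be the restriction of $\theta$ to a uniformly random $k$-subset. In time $(pD/\delta)^{O(1)}$, and with probability at least $1-\delta$, one can find a solution of $\Phi\widehat\beta=y$ with at most*
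$$K=Ck^2\delta^{-2}D\log^3(pD/\delta)$$
*nonzero entries. If $\Phi$ is $s$-independent with $s\ge K+k$, this solution is $\beta$.*

## IV. Application: Linear Regression

### A. Problem Formulation

Let $\sigma>0$, and normalize the columns of $\Phi$ to have norm at most one. Keep M1 and the independence of the active blocks. The laws $\nu_i$ may now be arbitrary, provided the algorithm can evaluate the probability of a box.

### B. Main Result and Discussion

**Theorem 4.** *Fix $m$, $\varepsilon\in(0,1)$ and $A\ge1$. Suppose that each $\nu_i$ is supported in $[-\sigma p^A,\sigma p^A]^m$, and let $p^{-A}\le\delta\le1/2$. For every design $\Phi$, there is a polynomial-time estimator that, with probability at least $1-2\delta$, has at most $K$ nonzero blocks and satisfies*
$$\|\Phi\widehat\beta-\Phi\beta\|^2\le\sigma^2K,\qquad K=C(m,\varepsilon,A)\,k\,(k/\delta)^\varepsilon\log^7p .$$
*In time $p^{O(\log p)}$, the same holds with $K=C(m,A)\,k\log^{14}p$.*

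*Proof.* Round each entry of $\beta$ to the nearest multiple of $\delta\sigma/p$. The result $\widetilde\beta$ obeys M1 and M2 with $B\le(3p^{A+1}/\delta)^m$, and $\|\Phi\widetilde\beta-\Phi\beta\|\le\delta\sigma$. Given $\beta$, the vector $y$ can therefore be coupled with a sample of $\mathcal N(\Phi\widetilde\beta,\sigma^2\mathrm{Id})$ so that they agree with probability at least $1-\delta$. Apply Theorem 1 to $\widetilde\beta$ with $\ell=\lceil2/\varepsilon\rceil$ or $\ell=\lceil\log p\rceil$, and use the triangle inequality. ∎

An error of order $\sigma^2km$ is unavoidable in general, even for orthonormal columns and a known support. The bounds of [7], [8] reach $O(\sigma^2km\log p)$ for incoherent designs. Theorem 4 comes within $k^\varepsilon\operatorname{polylog}(p)$ of this for every design, at constant $\delta$. Compared with [13], it removes the polynomial dependence on signal strength and lowers the exponent of $k$ from $2$ to $1+\varepsilon$. In exchange, it asks more of the coefficients than [7], [8] or [13] do.

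Theorem 4 also gives exact recovery for continuous laws. Suppose the active blocks have norms between $p^{-O(1)}$ and $p^{O(1)}$, and any $K+k$ blocks of $\Phi$ have least singular value at least $p^{-O(1)}$. Add to the noiseless data Gaussian noise of a small enough inverse-polynomial level. Then $\|\widehat\beta-\beta\|$ is less than the norm of every active block. The support of $\widehat\beta$ therefore contains $\mathcal S$, and solving the noiseless system on that support gives $\beta$.

## V. Conclusion

For random signals with a known law, near-optimal sparse approximation and regression can be carried out efficiently over every dictionary, and exact recovery needs only linear independence. The algorithms establish polynomial complexity but are not practical. We have not removed the factor $k^\varepsilon$ in polynomial time. Nor have we shown that linear independence alone gives nearly linear sparsity for continuous or unknown amplitudes.

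## Appendix A: Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* Finite signed measures on $\mathbb N^{\mathcal A}$ form a commutative Banach algebra under convolution. In it, the compound Poisson law with intensity $\pi$ is proportional to $\exp(\pi)$. Let $\rho_i$ be the law of the letter $(i,\alpha)$ with $\alpha\sim\nu_i$. Put $\vartheta=q/(1-q)$ and $\pi^{(j)}=j^{-1}\vartheta^j\sum_i\rho_i^{\,j}$. The law of the letters of $\beta$ is proportional to
$$\prod_i(1+\vartheta\rho_i)=\exp\Big(\sum_{j\ge1}(-1)^{j+1}\pi^{(j)}\Big).$$
Adding an independent compound Poisson variable of intensity $\sum_{j\text{ even}}\pi^{(j)}$ therefore gives the compound Poisson law of intensity $\sum_{j\text{ odd}}\pi^{(j)}$.

The measure $\pi^{(j)}$ lives on multisets of size $j$. Since $\vartheta\Lambda\le1/3$ and $r\vartheta\le4k/3$,
$$\sum_j\Lambda^j\|\pi^{(j)}\|\le r\sum_{j\ge1}(\vartheta\Lambda)^j\le2k\Lambda .$$
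Drop the terms with $j>\ell$ from both intensities. This removes mass at most $2k\Lambda^{-\ell}$, and so causes an error of at most $4k\Lambda^{-\ell}$. ∎

*Proof of Lemma 2.* Fix $a\in\mathcal H$ with $v_a\ne0$. Put $\hat v=v_a/\|v_a\|$ and $\xi=\langle\hat v,u\rangle$. For every multiset $x$, put $g_x=\langle\hat v,W\psi(x)\rangle$. Under $P$, by (3),
$$\xi=\sum_{x\in\mathcal H}g_x(\mathsf n_x-\pi_x)+\langle W\hat v,\omega\rangle,\qquad \sum_{x\in\mathcal H}\mu_xg_x^2+\sigma^2\|W\hat v\|^2\le1 .$$
We will approximate $\xi P$ by translates of measures with bounded densities.

For $0\le i<\lceil\log_2(1/\tau)\rceil$, define $h_i(t)=t\,\mathbf 1\{2^i<|t|/(3L)\le2^{i+1}\}$. Since $\mathbb E\xi^2\le1$,
$$\xi P=\xi\mathbf 1\{|\xi|\le3L\}P+\sum_ih_i(\xi)P+O^*(\tau). \tag{7}$$
Let $\mathcal N_i=\{x\in\mathcal H:|g_x|>2^i\}$, which has $\mu$-mass at most $4^{-i}$. By (2), the measure
$$P_i=\exp\Big(-\sum_{x\in\mathcal N_i}\pi_xT_x\Big)P$$
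is the unnormalized law of $(b,\omega)$ on the event that $\mathsf n_x=0$ for all $x\in\mathcal N_i$.

Let $\xi'$ be $\xi$ with the terms from $\mathcal N_i$ omitted. On that event, $|\xi-\xi'|\le\sum_{x\in\mathcal N_i}\pi_x|g_x|\le1$. The inequality $e^t-1-t\le t^2$ for $|t|\le1$ gives $\mathbb E\exp(\pm2^{-i}\xi')\le e$. Hence
$$P_i\big(|\xi|>3L\,2^i\big)\le2e^2\tau^3,\qquad\text{and so}\qquad \sum_i\|h_i(\xi)P_i\|=O^*(\tau). \tag{8}$$

Expanding the exponential gives $P-P_i=\sum_{w\ne0}\kappa_i(w)T_wP$, a sum over multisets, with
$$\sum_w\Lambda^{|w|}|\kappa_i(w)|\le\exp(4^{-i})-1\le2\cdot4^{-i}.$$
Also $h_i(\xi)T_wP=T_w\big(h_i(\xi+g_w)P\big)$. So (7) and (8) yield
$$\xi P=\sum_wT_w(F_{a,w}P)+O^*(\tau), \tag{9}$$
where $F_{a,0}=\xi\mathbf 1\{|\xi|\le3L\}$ and $F_{a,w}=\sum_i\kappa_i(w)h_i(\xi+g_w)$ for $w\ne0$. These are functions of $u$. They are bounded in absolute value by $\bar F_{a,0}=3L$ and $\bar F_{a,w}=3L\sum_i2^{i+1}|\kappa_i(w)|$, and
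$$\sum_w\Lambda^{|w|}\bar F_{a,w}\le27L.$$

Apply $\frac12\pi_a\|v_a\|D_a$ to (9), use $D_aT_w=D_{a+w}-D_w$, and sum over $a$. Since $D_0=0$, the right side becomes $\sum_{x\neq0}D_x(f_xP)+O^*(\tau)$, where
$$f_x=\frac12\sum_{a,w}\pi_a\|v_a\|\,F_{a,w}\,\big(\mathbf 1\{x=a+w\}-\mathbf 1\{x=w\}\big).$$
Define $c_x$ by the same formula, with $\bar F$ in place of $F$ and with the indicators added. Then $|f_x|\le c_x$. By the Cauchy–Schwarz inequality and (3),
$$\sum_x\Lambda^{|x|}c_x\le27L\sum_{a\in\mathcal H}\mu_a\|v_a\|\le27L\sqrt{MK}=R.$$
Discarding the terms with $|x|>\ell$ costs at most $2R\Lambda^{-\ell-1}$. The remaining terms involve only $\kappa_i(w)$ with $|w|\le\ell$, and these are given by the first $\ell$ convolution powers. ∎

## Appendix B: Proof of Lemma 3

Fix $\zeta$, and write $\approx$ for equality up to $O^*(\tau^7)$. We follow the measure $\lambda_\zeta(u)P_\pi$ through the round.

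**The exponential tilt.** Let $E=e^{\eta\langle\zeta,u\rangle}$. Then $EP=ZQ$ for a number $Z$ and a probability measure $Q$. Under $Q$, the multiset $b$ is compound Poisson with intensity
$$\pi^Q_x=\pi_xe^{\eta\langle\zeta,v_x\rangle}\mathbf 1\{x\in\mathcal H\},$$
and $\omega\sim\mathcal N(\eta\sigma^2W\zeta,\sigma^2\mathrm{Id})$ is independent of $b$.

For heavy $x$ we have $|\eta\langle\zeta,v_x\rangle|\le\sqrt n\,\tau\le1/2$. So (3) gives $1\le Z\le e^{n\eta^2}$ and $\mathbb E_PE^2\le e^{4n\eta^2}$. Consequently
$$Z=1+O^*(\tau^6),\qquad Q=P+O^*(\tau^3). \tag{10}$$
Under both $P$ and $Q$, each coordinate of $u$ has mean $O^*(\eta)$, variance at most $2$, and fourth cumulant at most $2\tau^{-4}$. By the Cauchy–Schwarz inequality, $\mathbb E\|u\|^3=O^*(\tau^{-2})$ under both laws.

**The probe.** For every vector $v$,
$$\Big|\lambda_\zeta(v)-e^{\eta\langle\zeta,v\rangle}+\tfrac12\eta^2\|v\|^2\Big|\le Cn^3\eta^3\|v\|^3\big(1+e^{\eta\langle\zeta,v\rangle}\big). \tag{11}$$
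If no coordinate is clipped, this follows by expanding $\lambda_\zeta(v)=e^{\eta\langle\zeta,v\rangle}/\prod_j\cosh(\eta v_j)$. Otherwise $n\eta\|v\|\ge1$, and it follows from $0\le\lambda_\zeta\le e$. Integrating (11) gives
$$\lambda_\zeta(u)P\approx ZQ-\tfrac12\eta^2\|u\|^2P .$$

The clusters outside $\mathcal H$ have total intensity at most $N\tau^4$. Thus $P_\pi\approx P+\sum_{x\notin\mathcal H}\pi_xD_xP$ by (2). The function $\lambda_\zeta$ is $O^*(\eta)$-Lipschitz, so
$$\lambda_\zeta(u)T_xP=\lambda_\zeta(v_x)T_xP+O^*(\tau^3)$$
for every $x$, including $x=0$, however large $v_x$ is. Therefore
$$\lambda_\zeta(u)P_\pi\approx ZQ-\tfrac12\eta^2\|u\|^2P+\sum_{x\notin\mathcal H}\pi_x\lambda_\zeta(v_x)D_xP+\alpha_0P \tag{12}$$
for a scalar $\alpha_0=O^*(\tau^4)$. Taking total masses proves the first assertion of the lemma. By (10), we also have $\lambda_\zeta(u)P_\pi=P+O^*(\tau^3)$.

**The perturbation.** Step (b) acts on measures as $1+\mathcal G$. The operator $\mathcal G$ has norm $O^*(\tau^4)$, because the step changes the pair only with that probability. Hence $\mathcal G(\lambda_\zeta(u)P_\pi)\approx\mathcal GP$. The insertions contribute exactly $\eta^2\sum_xD_x\big((c_x+f_x(u))P\big)$ to $\mathcal GP$.

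The other move is trivial if $\sigma=0$. If $\sigma>0$, condition on $b$ and put $\bar\omega=\omega/\sigma$. The move is $\bar\omega\mapsto\bar\omega+t(A\bar\omega+h)$, where
$$t=\tau^2/2,\qquad 0\preceq A=\sigma^2W^2\preceq\mathrm{Id},\qquad h=\sigma W(u-W\omega).$$
The vector $h$ depends only on $b$, and $\mathbb E\|h\|^2\le n$. The image law is $\mathcal N(th,(\mathrm{Id}+tA)^2)$.

The derivative of its density at $t=0$ is the standard Gaussian density times
$$\langle\bar\omega,A\bar\omega+h\rangle-\operatorname{tr}A=\langle W\omega,u\rangle-\operatorname{tr}A.$$
For $t\ge0$, the second derivative has $L^1$ norm at most $C(n+\|h\|^2)$. Since $\tau^4t=\eta^2/2$, Taylor's theorem gives
$$\mathcal GP\approx\eta^2\sum_xD_x\big((c_x+f_x(u))P\big)+\tfrac12\eta^2\big(\langle W\omega,u\rangle-\sigma^2\operatorname{tr}W^2\big)P. \tag{13}$$
This also holds when $\sigma=0$.

**The cancellation.** The Mecke identity $\mathbb E[\mathsf n_aF(b)]=\pi_a\mathbb EF(b+a)$ says that $(u-W\omega)P=\sum_{a\in\mathcal H}\pi_av_aD_aP$. Take the inner product with $u$, and note that $T_a$ shifts $u$ by $v_a$. This gives
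$$\|u\|^2P=\langle W\omega,u\rangle P+\sum_{a\in\mathcal H}\pi_aD_a\big(\langle v_a,u\rangle P\big)+\sum_{a\in\mathcal H}\pi_a\|v_a\|^2T_aP. \tag{14}$$
Add (12) and (13), and substitute (14). The terms containing $\langle W\omega,u\rangle$ cancel. By Lemma 2, the terms containing $f_x(u)$ and $\langle v_a,u\rangle$ cancel up to
$$\varepsilon_0=2\eta^2R\Lambda^{-\ell-1}+O^*(\tau^7).$$
Up to an error of this size, the measure after step (b) is $ZQ+\alpha P+\sum_x\epsilon_xD_xP$. Here $\alpha=O^*(\tau^4)$ is a scalar, and
$$\epsilon_x=\eta^2c_x+\begin{cases}-\frac12\eta^2\pi_x\|v_x\|^2,&x\in\mathcal H,\\ \pi_x\lambda_\zeta(v_x),&x\notin\mathcal H.\end{cases}$$

We have $\sum_x|\epsilon_x|=O^*(\tau^4)$. By (11) and (3), $\epsilon$ differs from $\pi^\zeta-\pi^Q$ by $O^*(\tau^7)$ in $\ell_1$. Using (10), we obtain
$$ZQ+\alpha P+\sum_x\epsilon_xD_xP\approx(Z+\alpha)\exp\Big(\sum_x(\pi^\zeta_x-\pi^Q_x)D_x\Big)Q .$$
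Step (c) recenters $\omega$. By (2), it turns the right side into $(Z+\alpha)P_{\pi^\zeta}$.

A measure within $\varepsilon_0$ of some multiple of a probability measure is within $2\varepsilon_0$ of the multiple that has its own total mass. Multiplying by $2^{-n}$ and summing over $\zeta$ completes the proof. ∎

## Appendix C: Proof of Lemma 4

Let $\gamma=1/L$, so that $\tau^{-\gamma}=e$, and define $V=\sum_x\mu_x^{1-\gamma}$. For nonnegative numbers $a_x$ indexed by $\mathcal X$,
$$\Big(\sum_xa_x\Big)^{1-\gamma}\le\sum_xa_x^{1-\gamma}\le e\Big(\sum_xa_x\Big)^{1-\gamma}. \tag{15}$$
Initially $V_0\le2ek\Lambda\le0.3M$. If $\sum_x\mu_x>M$, then $V\ge M/e\ge V_0+1$.

By (15) and Lemma 2, one round increases $V$ by at most $X+e^7\eta^2R$, where
$$X=\sum_x\mu_x^{1-\gamma}\big(\lambda_\zeta(v_x)^{1-\gamma}-1\big).$$
The clusters outside $\mathcal H$ contribute $O^*(\tau^4)$ to $X$. The heavy ones satisfy $e^{-1}\le\mu_x^{-\gamma}\le e^4$. Expanding their terms gives
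$$X=(1-\gamma)\eta\Big\langle\zeta,\sum_{x\in\mathcal H}\mu_x^{1-\gamma}v_x\Big\rangle+O^*(\tau^4).$$
By (3), the vector sum here has squared norm at most $\sum_{x\in\mathcal H}\mu_x^{1-2\gamma}\le e^8M$. Thus $X=O^*(\tau^3)$, and for uniform $\zeta$,
$$\mathbb EX^2\le e^8M\eta^2+O^*(\tau^7).$$

For uniform $\zeta$, Jensen's inequality gives $\mathbb E\lambda_\zeta(v_x)^{1-\gamma}\le1$ for every $x$. For heavy $x$ there is no clipping, and
$$\mathbb E\lambda_\zeta(v_x)^{1-\gamma}=\prod_j\frac{\cosh((1-\gamma)\eta v_{x,j})}{\cosh^{1-\gamma}(\eta v_{x,j})}=1-\tfrac12\gamma(1-\gamma)\eta^2\|v_x\|^2+O(\eta^4\|v_x\|^4).$$
By (3), it follows that $\mathbb EX\le-\gamma\eta^2K/8+O^*(\tau^7)$.

By the first assertion of Lemma 3, passing to the actual law of $\zeta$ changes both moments by $O^*(\tau^7)$. Now use $e^{LX}\le1+LX+L^2X^2$ and (1). Conditionally on the past,
$$\log\mathbb Ee^{L(V_{t+1}-V_t)}\le\eta^2\big(-K/8+e^8L^2M+e^7LR+O^*(\tau)\big)\le-\eta^2K/10$$
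for large $C_2$ and $C_3$.

Hence $\exp(LV_t+t\eta^2K/10)$, stopped when the rounds end, is a nonnegative supermartingale. By the maximal inequality, $V$ reaches $V_0+1$ with probability at most $e^{-L}=\tau$. The probability of completing $t_{\max}$ rounds is at most $e^{0.3ML-0.4ML}\le\tau$. ∎

## Appendix D: Proof of Theorem 3

This algorithm uses Gaussian probes and makes no insertions. All parameters are reset as follows:
$$L=C\log(pD/\delta),\quad \gamma=1/L,\quad \eta=e^{-4L},\quad q=\frac{k}{p-k+1},$$
$$M=48kLD/\delta,\qquad K=3000kL^2M/\delta,\qquad t_{\max}=\lceil10LM/(\eta^2K)\rceil .$$
We may assume $K<n$, since otherwise Gaussian elimination suffices. Then $k\le p/2$. Let $\phi_a$ denote column $a$ of $\Phi$.

**The algorithm.** A *candidate* is a pair $x=(a,\alpha)$ with $\alpha=\pm(1+\gamma)^j$, $j\ge0$ and $|\alpha|\le\Delta$. Its image is $\psi(x)=\alpha\phi_a$. There are at most $4LD$ candidates per column.

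At step $t$, draw $w_t=\eta W_ty+g_t$ with fresh $g_t\sim\mathcal N(0,\mathrm{Id})$. The matrix $W_t$, specified below, depends only on $w_1,\dots,w_{t-1}$. Define
$$\mathcal L_t(f)=\prod_{j\le t}\exp\big(\eta\langle W_jf,w_j\rangle-\tfrac12\eta^2\|W_jf\|^2\big).$$
This is the likelihood ratio of the first $t$ probes for the input $f$ against the input $0$.

Delete a candidate permanently when $\mathcal L_t(\psi(x))<e^{-L}$. For the survivors, put
$$\mu_x=q\mathcal L_t(\psi(x)),\qquad V_t=q\sum_x\mathcal L_t(\psi(x))^{1-\gamma},\qquad \Sigma=\sum_x\mu_x\psi(x)\psi(x)^* .$$
Give up if $V_t>M$ or $t=t_{\max}$. If $d=\operatorname{rank}\Sigma\le K$, stop and express $y$ in a basis of the range of $\Sigma$ chosen from the surviving columns. Otherwise continue with $W_{t+1}=\sqrt{K/d}\,(\Sigma^\dagger)^{1/2}$.

When step $t$ is executed, $V_{t-1}/q\le e^{L/2}$. So every survivor has $e^{-L}\le\mathcal L_{t-1}(\psi(x))\le e^L$ and $\|W_t\psi(x)\|\le\mu_x^{-1/2}\le e^L$.

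**Rounding.** Put $\psi_a=\theta_a\phi_a$. Choose a candidate $x_a$ with $\psi(x_a)=\rho_a\psi_a$ and $1/(1+\gamma)\le\rho_a\le1$. Directly from the definition,
$$\mathcal L_t(\psi(x_a))\ge\mathcal L_t(\psi_a)^{\rho_a}. \tag{16}$$
If step $t$ is executed and $x_a$ survives, this gives $\mathcal L_{t-1}(\psi_a)\le e\,\mathcal L_{t-1}(\psi(x_a))$. Hence, whatever the input,
$$\sum_{a:\ x_a\text{ survives}}q\mathcal L_{t-1}(\psi_a)\,W_t\psi_a\psi_a^*W_t\preceq4\,\mathrm{Id}. \tag{17}$$

**Regular steps.** Let $G_t(f,f')=\eta^2\sum_{j\le t}\langle W_jf,W_jf'\rangle$ and $G_t(f)=G_t(f,f)$. For $a\in\mathcal S$,
$$\log\mathcal L_t(\psi_a)=\tfrac12G_t(\psi_a)+J_t(a)+Z_t(a),$$
where $J_t(a)=G_t(\psi_a,y-\psi_a)$ and $Z_t(a)=\eta\sum_{j\le t}\langle W_j\psi_a,g_j\rangle$. The process $\exp(-Z_t(a)/2-G_t(\psi_a)/8)$ is a martingale. So, except with probability $ke^{-L/4}\le\delta/3$,
$$Z_t(a)\ge-\tfrac14G_t(\psi_a)-\tfrac12L\qquad\text{for all }a\in\mathcal S \tag{18}$$
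holds at all times.

Call step $t$ *regular* if it is executed and if, at all earlier times, (18) holds and $\max_{a\in\mathcal S}|J(a)|\le1$. At those earlier times,
$$\log\mathcal L(\psi_a)\ge\tfrac14G(\psi_a)-1-\tfrac12L\ge-L. \tag{19}$$
By (16), every $x_a$ with $a\in\mathcal S$ therefore survives up to a regular step $t$. Also $\log\mathcal L_{t-1}(\psi_a)\le L+1$, so $G_{t-1}(\psi_a)\le7L$.

We have $G(y)=\sum_{a\in\mathcal S}(G(\psi_a)+J(a))$ and $G(y-\psi_a)=G(y)-G(\psi_a)-2J(a)$. A regular step adds at most $\eta^2(2ke^L)^2\le1$ to either quantity. Thus, at a regular step,
$$G_t(y)\le8kL,\qquad G_t(y-\psi_a)\le8kL. \tag{20}$$

**Interference.** We remove one column from the signal by a change of measure, in the spirit of the Georgii–Nguyen–Zessin formula [26]. Let $\mathbb E'$ refer to a uniform $(k-1)$-subset $\mathcal S'$ and to the run of the same algorithm on $y'=\sum_{a\in\mathcal S'}\psi_a$. Note that $\binom p{k-1}/\binom pk=q$ and
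$$\mathcal L_t(y'+\psi_a)=\mathcal L_t(y')\,\mathcal L_t(\psi_a)\,e^{-G_t(\psi_a,y')}.$$
Before a regular step, the last factor is at most $e$. Using (20) and then (17),
$$\begin{aligned}
&\mathbb E\sum_{t\text{ regular}}\ \sum_{a\in\mathcal S}\eta^2\langle W_t\psi_a,W_t(y-\psi_a)\rangle^2\\
&\quad\le e\,\mathbb E'\sum_{\substack{t\text{ executed}\\ G_t(y')\le8kL}}\ \sum_{a:\ x_a\text{ survives}}q\mathcal L_{t-1}(\psi_a)\,\eta^2\langle W_t\psi_a,W_ty'\rangle^2\ \le\ 32e\,kL .
\end{aligned}$$
Suppose that $|J_t(a)|>1$ after a regular step. By the Cauchy–Schwarz inequality, the double sum on the first line then exceeds $1/(t_{\max}\eta^2)$. Since $t_{\max}\eta^2\le11LM/K$, Markov's inequality bounds the probability of this event by $\delta/3$.

**Termination.** At a regular step, put $v_x=W_t\psi(x)$. The conditional mean of the factor multiplying $\mathcal L(\psi(x))^{1-\gamma}$ is
$$\exp\big(-\tfrac12\gamma(1-\gamma)\eta^2\|v_x\|^2+(1-\gamma)\eta^2\langle v_x,W_ty\rangle\big).$$
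The exponent is at most $\eta^2e^{3L}$ in absolute value. Each term of $V_{t-1}$ is within a factor $e$ of the corresponding $\mu_x$. Moreover, $\sum_x\mu_x\|v_x\|^2=K$ and $\sum_x\mu_xv_xv_x^*\preceq\mathrm{Id}$. Deletions only decrease $V$. So, conditionally on $\mathcal S$ and the past,
$$\mathbb E[V_t-V_{t-1}]\le\eta^2\big(-\gamma K/7+\sqrt{eM}\,\|W_ty\|+1\big)\le\eta^2\big(-\gamma K/10+\|W_ty\|^2\big).$$

Let $t^*$ be the number of regular steps, which is a bounded stopping time. Since $V_0\le8kLD$, optional stopping and (20) give
$$\mathbb E\big[V_{t^*}+\gamma K\eta^2t^*/10\big]\le16kLD=\delta M/3 .$$
The algorithm therefore gives up at time $t^*$ with probability at most $\delta/3$.

Outside the three exceptional events, step $t^*+1$ fails to be regular only because the algorithm has stopped with $d\le K$. Inequality (19) still holds at time $t^*$, so every $x_a$ with $a\in\mathcal S$ survives. Hence $y$ lies in the range of $\Sigma$, and the output solves $\Phi\widehat\beta=y$ with at most $K$ nonzero entries. The final assertion follows as in Theorem 2. ∎
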